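\documentclass{amsart}
\usepackage{times,amsmath,amssymb,amsthm}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{defi}[thrm]{Definition}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\del}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Inhomogeneous solutions of pluriclosed flow]{Inhomogeneous Solutions of Pluriclosed Flow on Closed Complex Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Boling described the long time behavior of locally homogeneous solutions of pluriclosed flow on closed complex surfaces. We prove that his description holds for arbitrary initial metrics. On Kodaira surfaces, Inoue surfaces, and properly elliptic surfaces of Euler number zero, every solution is of type III and blows down to a homogeneous expanding soliton. On every Hopf surface, homogeneous or not, every solution is immortal and converges to a steady soliton modulo automorphisms of the universal cover.
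\end{abstract}

\maketitle

\section{Introduction}

Homogeneous solutions of a geometric flow are studied in the hope that they describe all the other solutions at large times. For three-dimensional Ricci flow, Lott \cite{Lo} justified this hope under a type III curvature bound and a diameter bound. We justify it for pluriclosed flow on complex surfaces, with no assumption on the solution.

A Hermitian metric $g$ with fundamental form $\omega$ is \emph{pluriclosed} if $\del\db\omega=0$. The pluriclosed flow of Streets and Tian \cite{ST10,ST13} is
\[\del_t\omega=-(\rho^b_\omega)^{(1,1)},\]
where $\rho^b$ is the Ricci form of the Bismut connection. Boling \cite[Theorems 1.1 and 1.2]{Bo} found the blowdown and Gromov-Hausdorff limits of its locally homogeneous solutions on compact surfaces, and Streets \cite{S20} built a geometrization conjecture on these examples. We remove the homogeneity of the metric from both theorems, and we also treat the Hopf surfaces that carry no locally homogeneous metric.

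A Hopf surface $M$ is finitely covered by $(\C^2\setminus0)/\langle\gamma\rangle$ for a contraction $\gamma$. Let $M_0$ be the surface obtained by replacing $\gamma$ with the diagonal linear map that has the same eigenvalues at the origin. Streets \cite{S19} constructed a steady gradient soliton on $M_0$. Zhang and Zhou \cite[Theorem 1.2]{ZZ} proved that it is the only one, up to scale and automorphism.

\begin{thrm}\label{main}
Let $M$ be a compact complex surface which has Euler number zero or admits a locally homogeneous Hermitian metric. Let $g(\cdot)$ be \emph{any} solution of pluriclosed flow on $M$, with maximal interval $[0,T)$ and lift $\tilde g$ to the universal cover.
\begin{enumerate}
\item $T<\infty$ if and only if $M$ is rational or birationally ruled.
\item If $M$ is a Hopf surface, there are automorphisms $\psi_t$ of $\C^2\setminus0$ such that $\psi_t^*\tilde g(t)$ converges in $C^\infty_{loc}$ to the lift of a steady soliton on $M_0$. If $M$ admits a locally homogeneous Hermitian metric, then $g(t)$ itself converges exponentially fast to a standard Hopf metric.
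\item In all other cases $|Rm|\le C/t$, and there are automorphisms $\psi_s$ of the universal cover such that
\[\tilde g_\infty(t)=\lim_{s\to\infty}s^{-1}\psi_s^*\tilde g(st)\]
exists in $C^\infty_{loc}$ and is a homogeneous expanding soliton.
\end{enumerate}
\end{thrm}

The hypothesis holds for every minimal non-K\"ahler surface except those of class VII with $b_2>0$. The collapse of the compact surface is also the one seen in the homogeneous case.

\begin{thrm}\label{gh}
In case (3) above, $(M,g(t)/t)$ has the following Gromov-Hausdorff limit as $t\to\infty$.
\begin{enumerate}
\item For a torus, hyperelliptic surface or Kodaira surface, it is a point.
\item For an Inoue surface it is a circle, of length $\sqrt{3/2}\log\lambda$ for type $S_A$ and $\sqrt2\log\lambda$ for types $S^\pm$. Here $\lambda>1$ generates the group of factors by which $\pi_1M$ dilates the upper half plane.
\item For a properly elliptic surface, it is the base orbifold with curvature $-1$.
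\item For a surface of general type, it is $M$ with its K\"ahler-Einstein metric.
\end{enumerate}
\end{thrm}

\emph{Remark:} For arbitrary initial data, convergence was known on K\"ahler manifolds with $c_1=0$ or $c_1<0$ by Streets \cite{S16,S26}, whose results we quote, and on the homogeneous Hopf surfaces by Garcia-Fernandez, Jordan and Streets \cite{GJS}. Long time existence was known on K\"ahler manifolds with nef canonical bundle \cite{S26}, on Kodaira and minimal non-K\"ahler properly elliptic surfaces \cite{GJS}, and on $S_A$ by Streets and Wang \cite{SW}; see also \cite{FSV}. On elliptic bundles, the asymptotics were known for torus invariant data \cite{S22}. Homogeneous solutions in higher dimensions are treated in \cite{FV,FLS}. To our knowledge, the new parts of the theorems are the asymptotics on Kodaira, properly elliptic, Inoue and non-homogeneous Hopf surfaces, and long time existence on $S^\pm$ and on those Hopf surfaces. For $S_A$ they settle the convergence conjecture and the type III question of \cite[\S3]{SW}.

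Section 2 writes the flow as a pair of Hermitian-Yang-Mills flows of rank two and lists the surfaces. Section 3 proves sharp a priori estimates on each surface and completes the Hopf case. Section 4 identifies the blowdown limits and proves the two theorems. Section 5 records what remains open.

\section{Background}

\subsection{Caloric Metrics}
We regard $g$ as a Hermitian form on $T^{1,0}$, so that the Riemannian metric is $2\re g$. Write
\[\Box=\del_t-g^{p\bar q}\del_p\del_{\bar q},\qquad \del\phi\cdot\db\psi=g^{p\bar q}\phi_p\psi_{\bar q}.\]
A \emph{subsolution} is a function with $\Box\phi\le0$; on $M$ its maximum is nonincreasing. The constants $c,C>0$ do not depend on $t$, and $A\sim B$ means $cB\le A\le CB$.

Let $T_{ip\bar q}=\del_ig_{p\bar q}-\del_pg_{i\bar q}$ and $\theta_i=g^{p\bar q}T_{pi\bar q}$. By \cite{ST10} the flow is
\begin{equation}\label{flow}
\dot g_{i\bar j}=\del_i\del_{\bar j}\log\det g+\del_{\bar j}\theta_i+\del_i\overline{\theta_j}=-S_{i\bar j}+Q_{i\bar j},
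\end{equation}
where $S$ is the second Chern-Ricci tensor and $Q_{i\bar j}=\sum T_{ip\bar q}\overline{T_{jp\bar q}}$ in a unitary frame.

\begin{defi}
A family $G(t)$ of Hermitian metrics on a holomorphic vector bundle is \emph{caloric} if $G^{-1}\dot G=g^{p\bar q}\del_{\bar q}\Upsilon_p$, where $\Upsilon=G^{-1}\del G$ in a holomorphic frame.
\end{defi}

Equivalently, $\Box|s|^2=-|\nabla s|^2$ for all local holomorphic sections $s$, where $\nabla=\del+\Upsilon$. It follows that $\Box\log|s|^2\le0$. Duals and tensor products of caloric metrics are caloric. In particular $\tr_GG'$ is a subsolution if $G$ and $G'$ are caloric.

On the trivial bundle with frame $e_1,e_2$, let $G(h,a)=h|\xi_1|^2+h^{-1}|\xi_2+a\xi_1|^2$. In the orthogonal frame $e=e_1-ae_2$, $e_2$ we have
\[\Upsilon e=\del\log h\;e+\del a\;e_2,\qquad \Upsilon e_2=h^{-2}\del\bar a\;e-\del\log h\;e_2 .\]
Testing the caloric condition on $|e_2|^2$ and $\langle e_1,e_2\rangle$ shows that it is equivalent to
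\begin{equation}\label{ha}
\Box\log h=h^{-2}|\db a|^2,\qquad \Box a=-2\,\del\log h\cdot\db a .
\end{equation}
We will use the functions
\[E=|\Upsilon|^2=2|\del\log h|^2+h^{-2}(|\del a|^2+|\db a|^2),\qquad J=|e_1\otimes e_2|^2=1+|a|^2/h^2.\]
If $G(h,a)$ is caloric, the $e\otimes e$ and $e_2\otimes e_2$ components of $\nabla(e_1\otimes e_2)$ give
\begin{equation}\label{J}
\Box J\le-h^{-2}\big(|\db a|^2+|\del a-2a\,\del\log h|^2\big).
\end{equation}

In holomorphic coordinates $(z,w)$ on a surface, write
\[g=x|dz|^2+y|dw+a\,dz|^2,\qquad h=\sqrt{x/y},\qquad h'=\sqrt{xy},\qquad \tau=T_{12\bar q}\,d\bar z^q .\]
Thus $\del\omega=i\,dz\wedge dw\wedge\tau$ and $\db\tau=0$. The next lemma is a rank two form of the description of the flow by generalized metrics in \cite{S16,JS,GJS}.

\begin{lemma}\label{pair}
Suppose that $\db b=\tau$ at $t=0$, and extend $b$ by $\dot b\,dz\wedge dw=\del\theta$. Then $\db b=\tau$ for all $t$, and both $G=G(h,a)=g/h'$ and $G'=G(h',b)$ are caloric.
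\end{lemma}
\begin{proof}
The first form of \eqref{flow} gives $\dot\tau=\db\dot b$. In dimension two $Q=h'^{-2}|\tau|^2g$. Hence the second form gives $\Box\log h'=h'^{-2}|\db b|^2$ and shows that $g/h'$ is caloric. Finally,
\[\dot b=\del_p(g^{p\bar q}\tau_{\bar q}),\qquad \del_pg^{p\bar q}=-g^{k\bar q}(2\del_k\log h'+\theta_k).\]
Since $(\theta_1,\theta_2)=(-g^{2\bar q}\tau_{\bar q},g^{1\bar q}\tau_{\bar q})$, we have $g^{k\bar q}\theta_k\tau_{\bar q}=0$. So $\Box b=-2\del\log h'\cdot\db b$.
\end{proof}

\subsection{Regularity and a Schwarz Lemma}
The following is the Calabi type estimate of \cite{S16,JS,GJS}.

\begin{lemma}\label{reg}
For a caloric metric on a trivial bundle, $E=|\Upsilon|^2$ is a subsolution. If $g$ is uniformly equivalent to the Euclidean metric and $b$ is bounded on a parabolic cylinder, then all derivatives of $G$ and $G'$ are bounded on smaller cylinders.
\end{lemma}
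\begin{proof}
We have $\dot\Upsilon_i=\nabla_i(G^{-1}\dot G)$. In a unitary frame the Bianchi identity turns this into $\dot\Upsilon_i=\nabla_p\nabla_{\bar p}\Upsilon_i-T_{ip\bar k}\nabla_{\bar p}\Upsilon_k$. The term $Q$ in \eqref{flow} then completes a square:
\[\Box E=-|\nabla\Upsilon|^2-\sum_{p,k}\Big|\nabla_{\bar p}\Upsilon_k+\sum_i\overline{T_{ip\bar k}}\,\Upsilon_i\Big|^2 .\]
Under the stated bounds $\Box\tr G\le-cE$ and $|\del\tr G|\le C\sqrt E$. Let $\chi$ be a cutoff function. At an interior maximum of $\chi^2E+K\tr G$, we eliminate $\del E$ by the first order condition and find $0\le CE+CK\sqrt E/\chi-cKE$. For large $K$ this bounds $\chi^2E$, and the same argument applies to $G'$. The entries of $G$ and $G'$ now solve uniformly parabolic scalar equations with bounded right hand sides. The Krylov-Safonov, $L^p$ and Schauder estimates finish the proof.
\end{proof}

\begin{lemma}\label{schwarz}
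Let $\hat a$ and $\hat h>0$ be functions on spacetime. Let $s_0,\dots,s_l$ be sections of a bundle with caloric metric, with $\db s_0=\dot s_0=0$ and
\[\db s_{j+1}=-c_j\,\db\hat a\;s_j,\qquad \dot s_{j+1}=-c_j\,\del_t\hat a\;s_j\]
for real constants $c_j$. Let $\nu_j>0$ be weights with $\hat h^2\nu_{j+1}/\nu_j$ constant. Put $\phi_j=\nu_j|s_j|^2$, $\Phi=\sum\phi_j$ and $\Theta=-\Box\hat a-2\del\log\hat h\cdot\db\hat a$. Then
\begin{align*}
\Box\Phi={}&\sum_j\phi_j\,\Box\log\nu_j-\sum_j\nu_j|\Xi_j|^2\\
&+\sum_{j<l}\Big[c_j^2\frac{\nu_{j+1}}{\nu_j}|\db\hat a|^2(\phi_{j+1}-\phi_j)+2c_j\nu_{j+1}\re\big(\Theta\langle s_j,s_{j+1}\rangle\big)\Big],
\end{align*}
where $\Xi_j=(\nabla+\del\log\nu_j)s_j-c_j\frac{\nu_{j+1}}{\nu_j}\del\bar{\hat a}\,s_{j+1}$, the last term being absent for $j=l$. Moreover $\sum\nu_j|\Xi_j|^2\ge|\del\Phi|^2/\Phi$.
\end{lemma}
\begin{proof}
Put $D^j=\nabla+\del\log\nu_j$. Then
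\[\Box\phi_j=\phi_j\Box\log\nu_j-\nu_j|D^js_j|^2-\nu_j|\db s_j|^2+2\nu_j\re\langle\dot s_j-g^{p\bar q}D^j_p\del_{\bar q}s_j,s_j\rangle,\]
\[\dot s_{j+1}-g^{p\bar q}D^{j+1}_p\del_{\bar q}s_{j+1}=c_j(\Theta s_j+D^js_j\cdot\db\hat a).\]
Sum over $j$ and complete the squares. The last claim follows from $\del\Phi=\sum\nu_j\langle\Xi_j,s_j\rangle$.
\end{proof}

For example, $s_0=e_2$, $s_1=e_1-\hat ae_2$, $\nu_0=\hat h$, $\nu_1=1/\hat h$ give $\Phi=\tr_{\hat G}G$, where $\hat G=G(\hat h,\hat a)$. In this case
\begin{equation}\label{basic}
\Box\log\Phi\le|\Box\log\hat h|+\hat h^{-2}|\db\hat a|^2+|\Theta|/\hat h .
\end{equation}

\subsection{Surfaces of Euler Number Zero}\label{list}
A surface of Euler number zero which is not birationally ruled is minimal. It is a torus or a hyperelliptic, Hopf, properly elliptic, Kodaira or Inoue surface \cite{BHPV,In,LYZ,Te}. In the last three cases it has a finite Galois cover which is a principal elliptic bundle over a curve $\Sigma$ of positive genus, or an Inoue surface of type $S^+$ or $S_A$ \cite{BHPV,In,Wa}. We replace $M$ by this cover.

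Let $\mathbb H$ be the upper half plane and $v=\im z$. The universal cover has coordinates $(z,w)$ and a coframe for which $\hat g=|\zeta^1|^2+|\zeta^2|^2$ descends to $M$:
\[\begin{array}{c|c|c|c|c}
&\text{cover}&\zeta^1&\zeta^2&\hat a\\\hline
\text{(E) properly elliptic}&\mathbb H\times\C&dz/v&dw+\hat a\,dz&i\epsilon/v,\quad\epsilon\in\{0,1\}\\
\text{(K) Kodaira}&\C^2&dz&dw+\hat a\,dz&\bar z\\
(S^+)&\mathbb H\times\C&dz/v&dw+\hat a\,dz&(m_0\log v-\im w)/v\\
(S_A)&\mathbb H\times\C&dz/v&\sqrt v\,dw&0
\end{array}\]
Here $m_0\in\R$. In cases (E) and (K), $\zeta^2$ is a connection form with harmonic curvature. In the first three cases the deck transformations have the form $(\gamma(z),w+\phi(z))$ and preserve $\zeta^2$; we put $\hat b=\hat a$. In case $(S_A)$ they are generated by a lattice of translations $L\subset\R\times\C$ and a map $(\lambda z,\lambda'w)$ which preserves $L$, with $\lambda|\lambda'|^2=1$; we put $\hat b=\bar w/2i$.

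The \emph{base} of $M$ is $\Sigma$ in case (E), a point in case (K), and the circle with coordinate $\log v$ modulo $\log\lambda$ for an Inoue surface. Fibers are those of the projection to the base. With $\omega_B=i\zeta^1\wedge\bar\zeta^1$, define functions on $M$ by
\[P=1/X=|\zeta^1|_g^2,\qquad R=|\zeta^2|_g^2,\qquad \omega\wedge\omega_B=Y\,\hat\omega\wedge\omega_B .\]

\begin{lemma}\label{coh}
After a parabolic rescaling of the solution, $Y$ has mean $1$ on every fiber at all times, and $b$ can be chosen so that $(b-\hat b)\,dz\wedge dw$ descends to $M$. Except in case (K), we have $\Box\log v=P/4$ and $P\le2/(t+t_0)$ for some $t_0>0$.
\end{lemma}
\begin{proof}
We have $\int\omega\wedge\del\db\phi=0$ for every function $\phi$ on the base. So the fiber mean $\bar Y$ is harmonic on $\Sigma$, or solves $\bar Y''+\bar Y'=0$ on the circle. It is therefore constant in space. The form $\omega_B$ is closed, $\omega_B^2=0$, and the Chern-Ricci form of $\hat g$ is a multiple of $\omega_B$. Hence $\int\omega\wedge\omega_B$ is constant in time by \eqref{flow}, and we rescale so that $\bar Y=1$.

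If $M$ is K\"ahler, then $H^{0,1}$ is spanned by closed forms. Otherwise $h^{0,1}=h^{1,0}+1$, and one more generator $\xi$ is needed. We may take $\xi=\bar\zeta^2$ in cases (E) and (K) and $\xi=\bar\zeta^1$ for Inoue surfaces, because $\del\xi$ is then a nonzero multiple of $\omega_B$. Thus $\del(\omega-\hat\omega)$ pairs to zero with $H^{0,1}$, and it is $\db$-exact by Serre duality. For $\hat g$ one computes $\tau=\db\hat b$, except in case $(S^+)$, where $\tau=\db(\hat b+2m_0/v)$ and $dz\wedge dw/v$ is a global form. This gives the required $b$ at $t=0$. The property persists because $\del\theta$ is a global form.

The formula for $\Box\log v$ is immediate. Since $x=hh'$, \eqref{ha} gives $\Box\log P\le-P/2$, and the maximum principle bounds $P$.
\end{proof}

\section{Pluriclosed Flow with Arbitrary Initial Data}

We begin with Hopf surfaces. For each of the four surfaces in the table we then prove that $T=\infty$ and that, for $t\ge1$,
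\begin{equation}\label{goal}
X\sim t\quad(X\sim\sqrt t\text{ in case (K)}),\qquad Y\sim1,\qquad |a-\hat a|\le Ch,\qquad|b-\hat b|\le Ch' .
\end{equation}

\subsection{Hopf Surfaces}
By \cite{Ko}, after passing to a finite cover $M$ is $M_\eps=(\C^2\setminus0)/\langle\gamma_\eps\rangle$, where
\[\gamma=\gamma_\eps:(z,w)\mapsto\big(\alpha z,\ \beta(w+\eps Az^m)\big),\qquad|\alpha|^2=e^{-A}<1,\qquad|\beta|=|\alpha|^m .\]
Either $\eps=0$ and $m\ge1$ is real, or $\eps=1$, $m$ is a positive integer and $\beta=\alpha^m$. In the second case we also use $M_\eps$ for $0\le\eps\le1$. Fix a smooth family $g_\eps$ of Hermitian metrics on these surfaces. The locally homogeneous case is $m=1$, $\eps=0$ \cite{Wa}. The holomorphic vector field $V=z\del_z+mw\del_w$ descends to $M$ and has no zeros.

\begin{lemma}\label{V}
We have $|V|_g\sim1$, and so $g\sim G/|V|_G^2$. Locally, $b$ can be chosen to be bounded wherever $g$ is bounded.
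\end{lemma}
\begin{proof}
Choose a $(1,0)$-form $\xi_0$ on $M$ with $\xi_0(V)=1$, and local holomorphic vector fields $U$ with $dz\wedge dw(U,V)=1$. Then $dz\wedge dw\wedge\db(\xi_0(U))$ is a global $\db$-closed form. If it were $\db(\phi\,dz\wedge dw)$, then $U'=U-(\xi_0(U)-\phi)V$ would be a holomorphic vector field on $\C^2\setminus0$ with $dz\wedge dw(U',V)=1$. This is impossible by Hartogs' theorem, since $V(0)=0$.

Next let $f$ be a real function with $f\circ\gamma=f+A$. The Poincar\'e-Lelong formula for $\log|z|^2+f$ gives
\begin{equation}\label{PL}
\int_M\omega\wedge i\del\db f=-2\pi\int_{\{z=0\}}\omega\ne0,
\end{equation}
so $\del\omega$ is not $\db$-exact either. Since $h^{2,1}=1$, we can take $b=c_0\xi_0(U)+\phi$ in Lemma \ref{pair}, with a constant $c_0\neq0$ and a global form $\phi\,dz\wedge dw$. That is, $b=\xi(U)$ for a global $(1,0)$-form $\xi(t)$ with $\xi(V)=c_0$.

Define a metric on $M$ by $|Z|_{g'}^2=|Z\wedge V|_g^2+|\xi(Z)|^2$. In the frame $U,V/c_0$ it equals $h'G(h',b)$, so $g'/h'$ is caloric. Hence $\tr_gg'$ is a subsolution. Since $\det g'=|c_0|^2\det g$, we get $g'\sim g$. Finally, $|V|_{g'}=|c_0|$ and $|b|\le|U|_{g'}$.
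\end{proof}

From now on let $f$ solve $\Box f=0$ with $f\circ\gamma=f+A$. Then each $e^{jf}$ is a caloric metric on the trivial line bundle. The functions
\[|\del f|^2,\qquad e^u=e^f|z|^2,\qquad e^f|dz|_g^2,\qquad N=e^{(m+1)f/2}|V|_G^2,\qquad 1/H=e^{-(m-1)f/2}/h\]
descend to $M$ and are subsolutions, so they are bounded. Note that $N\ge He^u\ge ce^u$. For a constant $k\ge1$ put
\[\tilde w=w-\eps fz^m,\qquad\hat a=-\eps mfz^{m-1},\qquad\hat h=ke^{-(m-1)f/2},\]
\[\Phi=\tr_{\hat G}G,\qquad\Psi=k^2e^u+e^{mf}|\tilde w|^2 .\]
Both $\Phi$ and $\Psi$ are functions on $M$. Since $V=z(e_1-\hat ae_2)+m\tilde we_2$, we have
\begin{equation}\label{NPsi}
\Psi/\Phi\le kN\le m^2\Phi\Psi .
\end{equation}
Write $Dz^j=\del z^j+jz^j\del f$ and $D\tilde w=\del\tilde w+m\tilde w\,\del f$. Then $\Theta=-\eps m\,Dz^{m-1}\cdot\db f$. When $\eps=1$ we have $\Box e^{(m-1)u}=-e^{(m-1)f}|Dz^{m-1}|^2_g$, which is bounded. So \eqref{basic} and the first formula in the proof of Lemma \ref{schwarz} give
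\begin{equation}\label{HPhi}
\Box\log\Phi\le C\eps k^{-2}e^{(m-1)u}+C\eps k^{-1}\big(-\Box e^{(m-1)u}\big)^{1/2},
\end{equation}
\begin{equation}\label{HPsi}
\Box\Psi=-\mathcal G-\eps e^{mu}|\del f|^2+2\eps e^{mf}\re\big(\bar{\tilde w}\,Dz^m\cdot\db f\big),
\end{equation}
where $\mathcal G=k^2e^f|Dz|_g^2+e^{mf}|D\tilde w|_g^2$ and $C$ is independent of $k$.

If $k=1$ and $\Phi\le C$, then $\Psi\sim N\le C$ and, by Lemma \ref{V},
\begin{equation}\label{Hg}
g\sim\Psi^{-1}\big(e^f|dz|^2+e^{mf}|dw+\hat a\,dz|^2\big),\qquad|d\Psi|+|\Box\Psi|\le C\Psi .
\end{equation}
The second estimate follows from the first, because $D\tilde w=dw+\hat a\,dz+(m\tilde w-\eps z^m)\del f$.

\begin{lemma}
We have $T=\infty$. If $\eps=0$, then $\Phi\le C$.
\end{lemma}
\begin{proof}
The second claim follows from \eqref{HPhi}. For either value of $\eps$, \eqref{HPhi} bounds $\Phi$ on bounded time intervals, and then $\Psi\sim1$ on such intervals by \eqref{Hg}. This bounds $f$ on compact subsets of $\C^2\setminus0$: if $f\to-\infty$ then $\Psi\to0$, and if $f\to+\infty$ with $\Psi$ bounded then $(z,w)\to0$. So $g\sim g(0)$ on bounded intervals, and Lemma \ref{reg} extends the flow.
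\end{proof}

When $\eps=1$ there is a second holomorphic vector field $W=z^m\del_w$ on $M$. Put
\[\mu=|V\wedge W|_g^2\sim e^{(m+1)u}/N^2\le C .\]

\begin{lemma}\label{escape}
Let $\eps=1$, and let $\phi$ be a subsolution on $M\times[t_1,\infty)$ such that $\mu\ge c$ on $\{\phi>0\}$. Then $\lim_{t\to\infty}\max_M\phi\le0$. In particular $\max_Me^u\to0$.
\end{lemma}
\begin{proof}
The function $\sigma=\im(w/z^m)$ is pluriharmonic on $M\setminus\{z=0\}$, and $|\del\sigma|^2=|V|_g^2/4\mu\sim1$ on $\{\phi>0\}$. For $\psi=(t+1)^{-\delta}\exp\big(-\sigma^2/K(t+1)\big)$ we compute
\[\frac{\Box\psi}\psi=\frac{2|\del\sigma|^2/K-\delta}{t+1}+\frac{\sigma^2(K-4|\del\sigma|^2)}{K^2(t+1)^2}.\]
This is nonnegative on $\{\phi>0\}$ if $K$ is large and then $\delta>0$ is small. So $\phi\le C\psi$ there. For the last claim take $\phi=e^u-\delta'$, with $\delta'>0$ arbitrary.
\end{proof}

\begin{lemma}
If $\eps=1$ and $m\ge2$, then $\Phi\le C$ and $\Psi\le Ce^{-ct}$.
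\end{lemma}
\begin{proof}
It suffices to prove this for one value of $k$. Choose $t_1$ so that $\delta^2=\max e^{(m-1)u}(t_1)$ is small. At time $t_1$ we have $\Phi=k/H+O(1/k)$. So for large $k$,
\[\Phi\le C_0k,\qquad\Psi\le2k^2\max e^u\qquad\text{at time }t_1.\]
Here $C_0$ and the constants below are independent of $t_1$ and $k$.

Suppose that $\Phi\le2C_0k$ on $[t_1,t_2]$. Then $N\ge c\Psi/k^2$ by \eqref{NPsi}. Multiply the identity
\[zD\tilde w-m\tilde wDz=(z\,dw-mw\,dz)-z^{m+1}\del f\]
by $e^{(m+1)f/2}$ and take norms. The left side is at most $C\sqrt{\Psi\mathcal G}/k$. Since $|z\,dw-mw\,dz|_g=|V|_g/h'$, the right side is at least $cN-C\delta e^u\ge cN/2$. Hence $\mathcal G\ge c\Psi/k^2$. The last term of \eqref{HPsi} is at most $C\delta\sqrt{\Psi\mathcal G}/k\le C\delta\mathcal G$. Therefore $\Box\Psi\le-2c_1\Psi/k^2$ for some $c_1>0$.

Put $\chi=e^{c_1(t-t_1)/k^2}$. We have shown that $e^{(m-1)u}\le C\delta^2\chi^{-2}$. Now \eqref{HPhi} and Young's inequality give
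\[\Box\big(\log\Phi+\delta^{-1}\chi e^{(m-1)u}\big)\le C\delta k^{-2}\chi^{-1}.\]
Integrating in time yields $\Phi\le e^{C\delta}C_0k$. For small $\delta$ this is less than $2C_0k$, so we can take $t_2=\infty$.
\end{proof}

\begin{prop}\label{compact}
There are linear maps $\psi_t$ preserving $V$ such that $\psi_t^{-1}\gamma\psi_t=\gamma_{\eps(t)}$ with $\eps(t)\to0$, and $\psi_t^*g(t)\sim g_{\eps(t)}$ for large $t$.
\end{prop}
\begin{proof}
If $m=1$ and $\eps=0$, then $\hat G$ is constant and we take $\psi_t=\mathrm{id}$.

\emph{The case $m>1$.} Take $k=1$, so that \eqref{Hg} holds for all time. Write $\Psi=e^u+e^{u'}$. The function $\mathcal M(t)=\max u$ is nonincreasing. We claim that $\log\Psi=\mathcal M+O(1)$ for large $t$.

Work in the fundamental domain $|\alpha|\le|z|\le1$ of $\{z\ne0\}$, where $u=f+O(1)$. By \eqref{Hg}, $|\del_w|_g\le C/\hat h$, so
\[|\hat h(z,w)-\hat h(z,0)|\le C|w|.\]
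Moreover $|w|\le|\tilde w|+\eps|f|\le(e^{(u'-u)/2}+o(1))\hat h$ as $t\to\infty$, since $f\le C-ct$ here when $\eps=1$. As $V$ is tangent to $\{w=0\}$ and $|Vf|\le C$, we have $f(z,0)=f_0+O(1)$, where $f_0=f(1,0)$. So for a large constant $K$,
\[u\le f_0+C\ \text{ where }u'\le u+K,\qquad u\ge f_0-C\ \text{ where }u'\le u-K .\]

To treat the region $u'>u+K$, consider $Z=\sqrt\Psi e^{-f/2}(e_1-\hat ae_2)$ on the universal cover. It has bounded length, and the derivative of $\zeta=ze^{f/2}/\sqrt\Psi$ along $Z+\bar Z$ is $1+O(|\zeta|)$. In this region $|\zeta|^2<e^{-K}$, so the flow of $Z+\bar Z$ leaves it in time at most one. Since $|d\log\Psi|\le C$, we get $\log\Psi\le f_0+C$ on all of $M$. In particular $f_0=\mathcal M+O(1)$.

It remains to bound $u'$ from below on the spacetime region $\{u'\ge u-K\}$. There
\[\Box u'=2\re\big(\Box\tilde w/\tilde w+\del\tilde w\cdot\db\tilde w/\tilde w^2\big)=O(\eps\Psi^{(m-1)/2}),\]
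which is integrable in time. On the lateral boundary $u'=u-K\ge\mathcal M-C$. As $\mathcal M$ is nonincreasing, the minimum principle gives $u'\ge\mathcal M-C$. This proves the claim.

Let $\psi_t$ be multiplication by $e^{\mathcal M/2}$. Then $\eps(t)=\eps e^{(m-1)\mathcal M/2}\to0$, and in the new coordinates $e^f|z|^2+e^{mf}|w-\eps(t)fz^m|^2\sim1$. As before, $f$ is then locally bounded, and \eqref{Hg} gives the result.

\emph{The case $m=\eps=1$.} Now $\gamma$ is linear, so $E$ descends to $M$ and is bounded. We first show that $G(p,t)\sim G(p,t')$ for $|t-t'|\le1$. Choose linear coordinates with $G(p,t)=I$ and $|p|=1$. As long as $I/2\le G(p,t')\le2I$, Lemma \ref{V} and the bound on $E$ show that, on a fixed ball about $p$, the metric $g$ is uniformly Euclidean, $G$ is uniformly Lipschitz in space, and $|\Box G_{i\bar j}|\le C$. Comparison with the barriers $C(\delta+\delta^{-1}|q-p|^2)+C'\delta^{-1}(t'-t)$ gives $|G(p,t')-I|\le C\sqrt{t'-t}$ for $t'\ge t$, which suffices.

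Next we show that $\min h\to\infty$. Otherwise $\max1/h$ decreases to a limit $\iota>0$. Apply Lemma \ref{escape} to $1/h-\iota+\delta$ for small $\delta>0$. We obtain points $(p_j,t_j)$ with $t_j\to\infty$, $1/h\to\iota$ and $\mu\to0$. The flows of $V$ and $W$ preserve $h$ and $\mu$. After pulling back by them, we may assume that $a(p_j,t_j)=0$ and $|p_j|=1$. Then a subsequence of $p_j$ converges to a point of $\{z=0\}$.

A fixed ball about this point has bounded $g(t_j)$-diameter. It meets both orbits, $\{z=0\}$ and $\{z\ne0\}$, of the group generated by $V$ and $W$. Since $|V|_g\le C$ and $|W|_g\le C/h\le C$, every compact set has bounded $g(t_j)$-diameter. So $G(t_j+t)$ is locally uniformly bounded for $|t|\le1$, and by Lemma \ref{reg} a subsequence of the flows converges smoothly. In the limit $1/h$ attains its maximum $\iota$ at time $0$. The strong maximum principle and \eqref{ha} give $\db a=0$. Then $a$ extends over the origin, contradicting $a\circ\gamma=a-A$.

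Now we show that $E\to0$. In Lemma \ref{schwarz} we have $\Theta=0$, $\Xi_0=\Upsilon s_0+k^{-2}\del f\,s_1$ and $\Xi_1=\Upsilon s_1+\del f\,s_0$. Hence
\[\Box\Phi\le C\Phi/k^2-E/(2\Phi).\]
Let $h_1=\min h(t_1)$. For large $k$ it follows that $\Phi\le C_1k/h_1$ on $[t_1,t_1+k^2]$. On this interval $\Box\big((t-t_1)E+2C_1k\Phi/h_1\big)\le C/h_1^2$, so $E\le C/h_1^2$ at its end. Thus $\max E\to0$.

Finally let $\psi_t^{-1}(z,w)=c(t)\,(hz,w+az)$, with $h$ and $a$ evaluated at a fixed point, and with $c(t)$ chosen to send that point to the unit sphere. Then $\eps(t)=1/h\to0$. In the new coordinates $G=I$ at that point, so $G\to I$ locally uniformly. Lemma \ref{V} completes the proof.
\end{proof}

\begin{cor}\label{hopf}
Part (2) of Theorem \ref{main} holds.
\end{cor}
\begin{proof}
Let $\Phi$ be the trace of $G$ with respect to $g_\eps/\sqrt{\det g_\eps}$. By \eqref{basic} and Lemma \ref{V}, $\Box\Phi\le C\Phi\tr_gg_\eps\le C\Phi^3$. So $\psi_t^*g(t+t')\sim g_{\eps(t)}$ for $0\le t'\le c$. By Lemma \ref{reg}, any sequence of these flows with $t\to\infty$ subconverges smoothly to a solution on $M_0\times(0,c)$.

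The lowest eigenvalue of $-4\Delta+\mathrm{Scal}-\frac1{12}|d^c\omega|^2$ is nondecreasing along pluriclosed flow, and it is constant only on steady gradient solitons \cite{OSW,ST13}. It is therefore constant on every limit solution, and these are solitons. By \cite[Theorem 1.2]{ZZ} they agree up to automorphism and scale. The scale is fixed by $\int_{S^3}d^c\omega$, which is conserved and is nonzero by \eqref{PL}. Hence the whole family converges once the $\psi_t$ are composed with suitable automorphisms of $M_0$.

Let $m=1$ and $\eps=0$. Convergence is known here \cite{GJS}, and we add a short proof of the rate. The geometry is uniformly bounded, and $\gamma$ acts on constant metrics of determinant one by unitary conjugation. So $G(t_1)$ lies within $C\max\sqrt{E(t_1)}$ of an invariant constant metric $\hat G$ of determinant one. Then $0\le\tr_{\hat G}G-2\le C\max E(t_1)$ at time $t_1$, and $\Box\tr_{\hat G}G\le-cE$. The maximum principle gives $(t-t_1)E\le C\max E(t_1)$, so $E$ decays exponentially. The same holds for $g'/\sqrt{\det g'}$. By interpolation, both metrics converge exponentially to constants, and so $g$ converges exponentially. In suitable linear coordinates the limit is conformally Euclidean, with a factor that is harmonic and homogeneous of degree $-2$. It is therefore a standard Hopf metric.
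\end{proof}

\subsection{Properly Elliptic Surfaces}
The following setup applies to (E), (K) and $(S^+)$. In these cases $(a-\hat a)dz$ and $(b-\hat a)dz$ descend to $M$. So
\[\tr_GG'=y+y^{-1}+|a-b|^2/x\]
is a subsolution on $M$, and $G\sim G'$.

Given $k(t)>0$, let $\hat h=k$ in case (K) and $\hat h=k/v$ otherwise. Let $\hat e=e_1-\hat ae_2$ and $\eta\in[\frac12,1]$. We apply Lemma \ref{schwarz} to $G\otimes G'$ with
\[s_0=e_2\otimes e_2,\qquad s_1=\hat e\otimes e_2+e_2\otimes\hat e,\qquad s_2=\hat e\otimes\hat e,\]
weights $(\hat h^2,\eta/2,\hat h^{-2})$, and $(c_0,c_1)=(2,1)$. The function $\Phi$ descends to $M$, $\phi_0=k^2P$, and
\begin{equation}\label{three}
\begin{split}
\Box\Phi\le{}&2(\phi_0-\phi_2)\Box\log\hat h+2\hat h^{-2}|\db\hat a|^2\big[\eta(\phi_1-\phi_0)+\eta^{-1}(\phi_2-\phi_1)\big]\\
&+2\re\Theta\big(\eta\langle s_0,s_1\rangle+\hat h^{-2}\langle s_1,s_2\rangle\big).
\end{split}
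\end{equation}
Put $n=\tr_{\hat G}G\cdot\tr_{\hat G}G'$. Since $G\sim G'$, we have $\Phi\sim\phi_0+\phi_2\sim n$. So a uniform bound on $\Phi$ gives $G\sim G'\sim\hat G$. This implies $T=\infty$ by Lemma \ref{reg}, and it gives \eqref{goal} with $X\sim k^2$.

\begin{prop}
In case (E), $T=\infty$ and \eqref{goal} holds.
\end{prop}
\begin{proof}
Take $\eta=1$ and $k^2=t+t_0$. Then $\Theta=0$, $\hat h^{-2}|\db\hat a|^2=\epsilon^2P/4k^2$, and
\[\Box\log\hat h=\frac1{2(t+t_0)}-\frac P4\ge0.\]
Also $\phi_0\le2$, so $\phi_2\ge\phi_0$ wherever $\Phi$ is large. At such points $\Box\Phi\le C(t+t_0)^{-2}\Phi$. Hence $\Phi$ is bounded.
\end{proof}

\subsection{Kodaira Surfaces}
In the next two cases the weight $\eta=1$ gives only a borderline inequality. We make it strict by taking $\eta$ slightly smaller.

Let $\left(\begin{smallmatrix}p&\bar r\\ r&q\end{smallmatrix}\right)$ be the Gram matrix of $\hat h^{1/2}e_2,\ \hat h^{-1/2}\hat e$ for $G$, divided by its trace. Thus $p+q=1$ and $r=(a-\hat a)/(h\tr_{\hat G}G)$. Write $o(1)$ for terms that tend to zero uniformly as $\Phi\to\infty$. This matrix and the corresponding one for $G'$ are uniformly equivalent, and they have trace one and determinant $o(1)$. Since equivalent rank one projections are equal, they differ by $o(1)$. Therefore
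\[(\phi_0,\phi_1,\phi_2)=n\big(p^2,\ 2\eta pq,\ q^2\big)+o(n).\]
So $\Phi=n\Pi+o(n)$, and the square bracket in \eqref{three} is $nF+o(n)$, where
\[\Pi=p^2+2\eta pq+q^2,\qquad F=\eta^{-1}q^2-\eta p^2-2(1-\eta^2)pq .\]

\begin{lemma}\label{poly}
For $\eta<1$ close to $1$, both
\[F_K=\tfrac14\Pi(p-q)+p^2F\qquad\text{and}\qquad F_S=\big(\tfrac18\Pi-\tfrac14p^2\big)(p-q)+\tfrac14pqF\]
are negative for all $p\in[0,1]$.
\end{lemma}
\begin{proof}
At $\eta=1$ they equal $-(2p+1)(p-\frac12)^2$ and $-\frac12(p-\frac12)^2$. At $p=\frac12$ they are positive multiples of $F=\frac14(1-\eta^2)(\eta^{-1}-2)$, whose $\eta$-derivative at $1$ is positive. By Taylor's formula both are at most
\[-\tfrac12(p-\tfrac12)^2-(1-\eta)\big(c-C|p-\tfrac12|\big)+C(1-\eta)^2\le-c(1-\eta)+C'(1-\eta)^2.\qedhere\]
\end{proof}

We fix such an $\eta$.

\begin{prop}
In case (K), $T=\infty$ and \eqref{goal} holds.
\end{prop}
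\begin{proof}
Here $\Theta=0$ and $|\db\hat a|^2=P=\phi_0/k^2$. Take $k^4=1+\Lambda t$, so that $\Box\log\hat h=\Lambda/4k^4$. For large $\Lambda$ we have $\Phi<\Lambda$ initially. At any point where $\Phi=\Lambda$, \eqref{three} gives
\[\Box\Phi\le2n^2k^{-4}\big(F_K+o(1)\big)<0 .\]
So $\Phi<\Lambda$ for all time.
\end{proof}

\subsection{Inoue Surfaces}
\begin{prop}
In case $(S^+)$, $T=\infty$ and \eqref{goal} holds.
\end{prop}
\begin{proof}
We compute $2\del\log\hat h=i\zeta^1$ and
\begin{equation}\label{dahat}
\db\hat a=\frac{\bar\zeta^2-m_0\bar\zeta^1}{2iv},\qquad
\del\db\hat a=\frac{\zeta^1\wedge\bar\zeta^2+\zeta^2\wedge\bar\zeta^1-3m_0\zeta^1\wedge\bar\zeta^1}{4v}.
\end{equation}
Since $\langle\zeta^2,\zeta^1\rangle_g=-v(a-\hat a)P$, this gives $\Theta=-\frac i2P\im(a-\hat a)-m_0P/4v$. Also $R=|\hat e|_G^2|e_2|_{G'}^2=npq+o(n)$. Writing $\mathcal E$ for terms of size $o(1)+O(1/k)$, we obtain
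\[\hat h^{-2}|\db\hat a|^2=\frac n{4k^2}(pq+\mathcal E),\qquad\frac\Theta{\hat h}=\frac n{2k^2}(-ip\im r+\mathcal E),\]
\[\eta\hat h\langle s_0,s_1\rangle+\hat h^{-1}\langle s_1,s_2\rangle=2n(\eta p+q)\bar r+o(n).\]
The last term of \eqref{three} is thus $2n^2k^{-2}\big(-p(\eta p+q)(\im r)^2+\mathcal E\big)$, whose main part is nonpositive.

Take $k^2=k_0^2+\Lambda t/4$, so that $\Box\log\hat h=(\Lambda/8-\phi_0/4)/k^2$. Where $\Phi=\Lambda$ we find
\[\Box\Phi\le2n^2k^{-2}(F_S+\mathcal E).\]
Choose $k_0$ large and then $\Lambda$ large. Then this is negative and $\Phi<\Lambda$ initially, so $\Phi<\Lambda$ for all time.
\end{proof}

On $S_A$ the metrics $G$ and $G'$ cannot be compared. We use the collapse of the fibers instead.

\begin{prop}
In case $(S_A)$, $T=\infty$ and \eqref{goal} holds.
\end{prop}
\begin{proof}
\emph{Step 1: rough bounds.} The functions $J$, $E$ and $H=v^{3/2}h=\sqrt{X/Y}$ descend to $M$. By \eqref{J}, $J\le C$, that is, $|a|\le Ch$. From $1/H=v^{-3/2}|e_2|_G^2$, $JH=v^{3/2}|e_1|_G^2$ and $R=J/Y=v|e_1|_G^2|e_2|_{G'}^2$ we get
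\begin{equation}\label{H}
\Box\log H\ge\tfrac38P,\qquad\Box\log(JH)\le\tfrac38P,\qquad\Box\log R\le\tfrac14P .
\end{equation}
Hence $c\le H\le C(t+t_0)^{3/4}$ and, as in \cite{SW}, $R\le C(t+t_0)^{1/2}$.

Apply Lemma \ref{schwarz} to $G\otimes G'$, with $\hat b$ in place of $\hat a$, with $s_0=e_2\otimes e_2$ and $s_1=e_2\otimes(e_1-\hat be_2)$, and with weights $k^2/v^2$ and $1/v$. Then $\phi_0=k^2P$ and $\phi_1=Y(1+|b-\hat b|^2/h'^2)$. Also $|\db\hat b|^2=R/4v$ and $\Theta=\del\log v\cdot\db\hat b$. So
\begin{equation}\label{SA}
\begin{split}
\Box\Phi&\le\frac{2\dot k}k\phi_0-\frac P4\phi_1+\frac R{4k^2}(\phi_1-\phi_0)+\frac{\sqrt{PR\phi_0\phi_1}}{2k}\\
&\le\Big(2k\dot k+\frac R4\Big)P+\Big(\frac R{4k^2}-\frac P8\Big)\phi_1 .
\end{split}
\end{equation}
With $k^2=K(t+t_0)^{3/2}$ and $K$ large, this is at most $C(t+t_0)^{-1/2}+\frac14(t+t_0)^{-1}\Phi$. Therefore $Y\le\Phi\le C(t+t_0)^{1/2}$. These bounds control $g^{\pm1}$ and $b$ on bounded time intervals, so $T=\infty$.

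\emph{Step 2: $E\le Ct^{-1}\log^2t$ for large $t$.} On $M\times[t_1/2,t_1]$ let $U=\max\log H-\log H$, the maximum being over this whole set. Then $0\le U\le C\log t_1$ and
\[\Box U^2\le-2|\del\log H|^2\le-|\del\log h|^2+CP.\]
By \eqref{J}, $\Box(2J+KU^2)\le-E+C/t$ for large $K$. The claim follows from the maximum principle for $(t-t_1/2)E+2J+KU^2$.

\emph{Step 3: $Y\sim1$.} Fix a large time $t$ and put $\varrho=\sqrt t/\log^2t$. Let $p=(z_0,w_0)$ be a point with $Y(p)\ge\delta\max Y$. The constants in this step may depend on $\delta$. Consider the bidisc
\[\mathcal D=\{|z-z_0|<\varrho/\sqrt{x(p)},\ |w-w_0|<\varrho/\sqrt{y(p)}\}.\]
Since $X\ge t/2$, we have $v\sim v(p)$ and $y\le Cy(p)$ on $\mathcal D$. A segment in $\mathcal D$ from $p$ along which $h\le2h(p)$ has length at most $C\varrho$. By Step 2, $\log h$ changes by $O(1/\log t)$ along it. So $h\sim h(p)$ on $\mathcal D$.

Rescale $\mathcal D$ to the unit bidisc. Then $g=\varrho^2\phi\,g_1$, where $\phi=y/y(p)$, and where $g_1$ is uniformly Euclidean and, by Step 2, uniformly Lipschitz. In real coordinates the equation $\del\db\omega=0$ reads
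\[\del_k\big(A^{kl}\del_l\phi+(\del_lA^{kl})\phi\big)=0,\]
with $A$ given by the cofactor matrix of $g_1$. The Harnack inequality \cite[Theorem 8.20]{GT} gives $Y\ge cY(p)$ on the concentric bidisc of half the size.

This smaller bidisc meets $\{v=v(p)\}\cong\R\times\C$ in the product of an interval and a disc, of volume $\mathcal V\sim\varrho^3/(HY^{3/2})(p)$. A power of $(\lambda z,\lambda'w)$ preserves $L$ and volume and makes the two radii comparable. So the image of this set fills a proportion at least $c\min(1,\mathcal V)$ of the fiber $(\R\times\C)/L$, and it is the whole fiber if $\mathcal V$ is large.

First let $p$ be a maximum point of $Y$. The fiber mean of $Y$ is $1$, so Step 1 gives
\[1\ge c\min\big(Y(p),\ \varrho^3H(p)^{-1}Y(p)^{-1/2}\big)\ge c\min\big(Y(p),\ \sqrt t/\log^6t\big).\]
Hence $Y\le C$. Now in any fiber choose $p$ with $Y(p)=1$. Then $\mathcal V\ge ct^{3/4}/\log^6t$, so $Y\ge c$ on the whole fiber.

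\emph{Step 4.} We now have $P\sim H^{-2}\sim(JH)^{-2}$. The first two inequalities of \eqref{H} and the maximum principle give $X\sim H^2\sim t+t_0$. Also $R\le C$. So \eqref{SA} with $k^2=K(t+t_0)$ and $K$ large gives $\Box\Phi\le(C-c\Phi)/(t+t_0)$. Thus $\Phi\le C$, which bounds $|b-\hat b|/h'$.
\end{proof}

\section{Blowdown Limits}

Let $M$ be one of the four surfaces in the table. Put $\psi_s(z,w)=(s^{1/4}z,s^{1/2}w)$ in case (K) and $\psi_s(z,w)=(z,s^{1/2}w)$ otherwise. Let
\[g_s(t)=s^{-1}\psi_s^*\tilde g(st),\qquad\varphi=(a-\hat a)/h.\]
We rescale $b\,dz\wedge dw$ in the same way as $g$. The bounds \eqref{goal} are invariant under this rescaling, except that $\epsilon$ and $m_0$ are multiplied by $s^{-1/2}$. By Lemma \ref{reg}, every sequence $g_{s_j}$ with $s_j\to\infty$ subconverges in $C^\infty_{loc}$. The limit is a solution for $t\in(0,\infty)$, and it satisfies \eqref{goal} for all $t>0$ with $\epsilon=m_0=0$. We call it a \emph{limit flow}.

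\begin{lemma}\label{lim}
In a limit flow, $Y=1$, and $X$ and $\varphi$ are constant along the lifted fibers. The functions $X$ and $|\varphi|$ descend to the base, and so does $(a-\hat a)\,dz$ in case (E) and $\varphi$ in case $(S^+)$. In some limit flow, $|\varphi|$ attains at $t=1$ the spacetime maximum
\[\varphi^*=\limsup_{t\to\infty}\max_M|\varphi|.\]
\end{lemma}
\begin{proof}
For $s\ge1$, the preimages under $\psi_s$ of a compact set lie in a fixed compact set. So on a given compact set $\log X$, $Y$ and $\varphi$ have $g(t)$-gradient $O(t^{-1/2})$. They are invariant under the fundamental group of a fiber. By \eqref{goal} the fibers have diameter $o(\sqrt t)$. For Inoue surfaces this holds because the leaves $\{z=\mathrm{const}\}$ are dense in the fibers, as in \cite{TW,Bo}. Hence the oscillation of the three functions on each fiber tends to zero. Together with Lemma \ref{coh} this gives the first claim. Invariance under the other deck transformations passes to the limit, since $\psi_s$ fixes $z$ when the base is not a point. For the last claim, choose $s_j$ realizing the upper limit.
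\end{proof}

In each case we show that there is only one limit flow $g_\infty$. Then $g_s\to g_\infty$ as $s\to\infty$, and $\psi_s^*g_\infty(st)=sg_\infty(t)$, so $g_\infty$ is an expanding soliton. The limits below are the homogeneous solitons of \cite[\S4]{Bo}.

\subsection{The Properly Elliptic Case}
\begin{prop}\label{limE}
In case (E), $g_\infty=\frac t2v^{-2}|dz|^2+|dw|^2$.
\end{prop}
\begin{proof}
In a limit flow $\hat a=0$ and $J=1+|\varphi|^2$. Take one that attains $\varphi^*$. By \eqref{J} and the strong maximum principle, $|\varphi|\equiv\varphi^*$ and $\db a=0$ for $t\le1$. The holomorphic form $a\,dz$ on $\Sigma$ has a zero, since the genus is at least two. Hence $\varphi^*=0$, and $a=0$ in every limit flow.

Now \eqref{ha} reads $\Box\log X=\kappa/X$, with $\kappa=\frac12$. On the compact base, $\max X-\kappa t$ is therefore nonincreasing and $\min X-\kappa t$ is nondecreasing. Both tend to zero as $t\to0$. So $X=\kappa t$.
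\end{proof}

\subsection{The Kodaira Surface Case}
\begin{prop}
In case (K), $g_\infty=2\sqrt t\,|dz|^2+|dw+\bar z\,dz|^2$.
\end{prop}
\begin{proof}
In a limit flow $x=h^2$ and $a-\bar z$ depend only on $t$, and they tend to zero as $t\to0$. By \eqref{ha}, $\dot a=0$ and $\dot x=2/x$.
\end{proof}

\subsection{The Inoue Surface Cases}
\begin{prop}
In case $(S_A)$, $g_\infty=\frac{3t}4v^{-2}|dz|^2+v|dw|^2$.
\end{prop}
\begin{proof}
As in Proposition \ref{limE}, some limit flow has $|\varphi|\equiv\varphi^*$ and $\db a=0$ at $t=1$. Since $a$ depends only on $v$, it is constant. But $|\varphi|\sim|a|v^{3/2}$, so $\varphi^*=0$. Then $\Box\log X=3/(4X)$ in every limit flow, and we conclude as before.
\end{proof}

\begin{prop}
In case $(S^+)$, $g_\infty=tv^{-2}|dz|^2+|dw-v^{-1}\im w\,dz|^2$.
\end{prop}
\begin{proof}
In a limit flow write $a=\hat a+(A+iB)/v$. The real functions $A$, $B$ and $X$ depend only on $t$ and $\sigma=\log v$, and they are periodic in $\sigma$. On such functions $\Box=\del_t-(4X)^{-1}(\del_\sigma^2-\del_\sigma)$. Put $\ell=(\log X)_\sigma$ and $Z=A_\sigma+i(B_\sigma-2B)$. By \eqref{dahat} with $m_0=0$,
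\[\db a=\frac1{2iv}\big(\overline{dw+a\,dz}-Z\bar\zeta^1\big),\qquad\Box\hat a=\frac A{2vX}.\]
So \eqref{ha} becomes
\[4X\Box A=-\ell A_\sigma,\qquad4X\Box B=-2B-\ell(B_\sigma-2B),\qquad4X\Box\log X=4+2|Z|^2/X .\]
Since $|A|\le C\sqrt t$, the maximum principle applied from $t\to0$ gives $A=0$. Where $B\ne0$, the function $U=\log|\varphi|^2=\log(B^2/X)$ satisfies
\[4X\Box U\le\tfrac12U_\sigma^2-\tfrac12(\ell-4)^2 .\]
If $\varphi^*>0$, then in a limit flow that attains it the strong maximum principle gives $\ell\equiv4$ at $t=1$. This contradicts the periodicity of $X$. So $B=0$ in every limit flow. Then $\Box\log X=1/X$, and $X=t$ as before.
\end{proof}

We can now prove the two theorems.

\begin{proof}[Proof of Theorem \ref{main}]
A rational or birationally ruled surface contains a curve on which $c_1$ is positive. The area of this curve decreases linearly, so $T<\infty$. Suppose that $M$ is not of this kind.

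If its Euler number is nonzero, then $M$ is covered by the ball or the bidisc \cite{Wa}, and $c_1<0$. In that case the flow is immortal and $g(t)/t$ converges smoothly to the K\"ahler-Einstein metric \cite[Theorem 1.2]{S26}. On tori and hyperelliptic surfaces, the flow is immortal and converges exponentially to a flat metric \cite[Theorem 1.3]{S26}. Part (3) follows in these cases, with $\psi_s$ the identity or a dilation. Hopf surfaces are covered by Corollary \ref{hopf}.

The remaining surfaces are finitely covered by those in the table of \S\ref{list}. For these, Section 3 shows that $T=\infty$, and this section gives the blowdown limit. The preimages under $\psi_s$ of a fundamental domain lie in a fixed compact set, so the smooth convergence of $g_s(1)$ gives $|Rm|\le C/t$ on $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gh}]
Tori, hyperelliptic surfaces and surfaces of general type were treated in the previous proof. Kodaira surfaces have diameter $O(t^{1/4})$ by \eqref{goal}. In cases (E), $(S_A)$ and $(S^+)$, the convergence of $g_s(1)$ shows that
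\[g(t)=(1+o(1))\big(\kappa t|\zeta^1|^2+|\zeta^2|^2\big)\]
uniformly on the finite cover, with $\kappa=\frac12,\frac34,1$ respectively.

We finish as in \cite{TW,Bo}. Give the base the Riemannian metric $2\kappa v^{-2}|dz|^2$ or $2\kappa(d\log v)^2$. For the metric $g(t)/t$, the projection is $(1+o(1))$-Lipschitz, curves in the base have lifts of almost the same length, and the diameters of the fibers tend to zero. So the projection is an $o(1)$-Gromov-Hausdorff approximation. The finite covering group preserves the limit tensor $\kappa|\zeta^1|^2$. Hence it preserves the fibration and acts isometrically on the base. The convergence therefore passes to the quotient, which gives the stated limits.
\end{proof}

\section{Conclusion}

The homogeneous solutions of \cite{Bo}, together with the steady solitons of \cite{S19}, describe the large time behavior of every immortal solution on a compact surface of Euler number zero. Among minimal non-K\"ahler surfaces, only those of class VII with $b_2>0$ remain. We prove nothing about them, since our estimates use the global coordinates on the universal cover. We also obtain no rate of convergence in the new cases. In higher dimensions, the argument for $S_A$ suggests an approach to the conjecture of \cite{SW} on Oeljeklaus-Toma manifolds. It would need a replacement for Lemma \ref{pair}, which relies on the fact that $Q$ is a multiple of $g$ on a surface.

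\begin{thebibliography}{99}
\bibitem{BHPV} W. Barth, K. Hulek, C. Peters and A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.
\bibitem{Bo} J. Boling, \emph{Homogeneous solutions of pluriclosed flow on closed complex surfaces}, arXiv:1404.7106.
\bibitem{FLS} E. Fusi, R. Lafuente and J. Stanfield, \emph{Homogeneous generalized Ricci flows II}, arXiv:2608.25619.
\bibitem{FSV} E. Fusi, J. Stanfield and L. Vezzoni, \emph{Long-time existence of the pluriclosed flow on some fibrations}, arXiv:2606.23540.
\bibitem{FV} E. Fusi and L. Vezzoni, \emph{On the pluriclosed flow on Oeljeklaus-Toma manifolds}, arXiv:2206.13149.
\bibitem{GJS} M. Garcia-Fernandez, J. Jordan and J. Streets, \emph{Non-K\"ahler Calabi-Yau geometry and pluriclosed flow}, arXiv:2106.13716.
\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.
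\bibitem{In} M. Inoue, \emph{On surfaces of class $VII_0$}, Invent. Math. 24 (1974).
\bibitem{JS} J. Jordan and J. Streets, \emph{On a Calabi-type estimate for pluriclosed flow}, Adv. Math. 366 (2020).
\bibitem{Ko} K. Kodaira, \emph{On the structure of compact complex analytic surfaces, II}, Amer. J. Math. 88 (1966).
\bibitem{LYZ} J. Li, S.-T. Yau and F. Zheng, \emph{On projectively flat Hermitian manifolds}, Comm. Anal. Geom. 2 (1994).
\bibitem{Lo} J. Lott, \emph{Dimensional reduction and the long-time behavior of Ricci flow}, Comment. Math. Helv. 85 (2010).
\bibitem{OSW} T. Oliynyk, V. Suneeta and E. Woolgar, \emph{A gradient flow for worldsheet nonlinear sigma models}, Nuclear Phys. B 739 (2006).
\bibitem{S16} J. Streets, \emph{Pluriclosed flow, Born-Infeld geometry, and rigidity results for generalized K\"ahler manifolds}, Comm. Partial Differential Equations 41 (2016).
\bibitem{S19} J. Streets, \emph{Classification of solitons for pluriclosed flow on complex surfaces}, Math. Ann. 375 (2019).
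\bibitem{S20} J. Streets, \emph{Pluriclosed flow and the geometrization of complex surfaces}, arXiv:1808.09490.
\bibitem{S22} J. Streets, \emph{Ricci-Yang-Mills flow on surfaces and pluriclosed flow on elliptic fibrations}, Adv. Math. 394 (2022).
\bibitem{S26} J. Streets, \emph{Pluriclosed flow on K\"ahler manifolds}, arXiv:2611.11614.
\bibitem{ST10} J. Streets and G. Tian, \emph{A parabolic flow of pluriclosed metrics}, Int. Math. Res. Not. (2010).
\bibitem{ST13} J. Streets and G. Tian, \emph{Regularity results for pluriclosed flow}, Geom. Topol. 17 (2013).
\bibitem{SW} J. Streets and X. Wang, \emph{Pluriclosed flow on Oeljeklaus-Toma manifolds}, arXiv:2512.11246.
\bibitem{Te} A. Teleman, \emph{Projectively flat surfaces and Bogomolov's theorem on class $VII_0$ surfaces}, Internat. J. Math. 5 (1994).
\bibitem{TW} V. Tosatti and B. Weinkove, \emph{The Chern-Ricci flow on complex surfaces}, Compos. Math. 149 (2013).
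\bibitem{Wa} C. T. C. Wall, \emph{Geometric structures on compact complex analytic surfaces}, Topology 25 (1986).
\bibitem{ZZ} J. Zhang and K. Zhou, \emph{On compact steady pluriclosed soliton surfaces}, arXiv:2608.30638.
\end{thebibliography}

\end{document}
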